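\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\la}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal X}
\newcommand{\N}{\mathcal N}
\newcommand{\V}{\mathcal V}
\newcommand{\loc}{{\rm loc}}

\begin{document}

\title{{\bf Second-order variational principle for the joint measures of the random field Ising model}}
\author{Claude}
\date{Autonomous unpublished manuscript}
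\maketitle

\begin{abstract}
In the ordered random field Ising model, the joint laws $K^+$ and $K^-$ of spins and fields have zero relative entropy density but different conditional probabilities. This is the standard counterexample to the variational principle for weakly Gibbsian measures. We show that the principle is restored at the next order. In dimension $d\ge3$, at every temperature below the critical temperature of the pure model and for weak fields, the empirical field in a cube of side $L$ satisfies under $K^+$ a large deviation principle with speed $L^{d-2}$. The rate function is finite exactly on the measures of zero relative entropy density, which are the mixtures of $K^+$ and $K^-$, and it vanishes only at $K^+$. We also compute the rate of an arbitrary macroscopic droplet. It is proportional to the squared $L^2$ norm of the smallest variational mean curvature of the droplet. The Imry--Ma argument thus becomes an exact large deviation principle.
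\end{abstract}

\section{Introduction}

Many measures of statistical mechanics are not Gibbsian \cite{EFS}, and Dobrushin's program asks how much of the thermodynamic formalism survives for them. Its central test is the variational principle, which says that zero relative entropy density is equivalent to equality of conditional probabilities. K\"ulske, Le Ny and Redig \cite{KLR} proved this principle for quasilocal measures and for a class of almost Gibbsian measures. They also showed that it fails in a basic model. Let $K^\pm$ be the joint law of spins and fields in the $\pm$ phase of the random field Ising model. Both measures are weakly Gibbsian \cite{Ku}. In the ordered regime $h(K^-|K^+)=0$, and yet $K^-$ is not consistent with the specification of $K^+$.

Relative entropy density is the rate function for large deviations of volume order. The counterexample therefore says that this order is too coarse to exclude $K^-$. It leaves three questions open. Which measures have zero relative entropy density with respect to $K^+$? At which order are the spurious ones excluded? Which functional excludes them?

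For the pure Ising model the next order is the surface order $L^{d-1}$, and the functional is the surface energy \cite{Sch,Pi,Bo99,CP}. Surface order also governs phase coexistence for random ferromagnetic couplings \cite{Wo}. For random fields, the argument of Imry and Ma \cite{IM} suggests another answer. The field energy of a region of size $L$ has variance of order $L^d$. It should therefore pay for a domain wall with probability $\exp(-cL^{2(d-1)}/L^d)=\exp(-cL^{d-2})$. This estimate underlies the droplet theory of Huse and Fisher \cite{HF}. Rigorous work has concentrated on showing that such events are rare enough to allow long-range order. The relevant bounds go back to \cite{Ch,FFS}. Order was proved by Imbrie \cite{Im} and by Bricmont and Kupiainen \cite{BK}, then by a much simpler method by Ding and Zhuang \cite{DZ}, and at all subcritical temperatures, for weak Gaussian fields, by Ding, Liu and Xia \cite{DLX}. These works give neither the exact asymptotics nor their dependence on the shape of the droplet.

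In this paper we answer the three questions for $d\ge3$, every $\beta>\beta_c$ and weak fields. We prove that the $K^+$-probability of finding the minus phase in the region $LE$, and the plus phase elsewhere, is $\exp(-L^{d-2}(I+o(1)))$, where
\[
I=\frac1{2s^2}\min\Big\{\int_{\R^d}g^2\ :\ E\text{ minimizes }F\mapsto P_\tau(F)-\int_Fg\Big\}.
\]
Here $P_\tau$ is the perimeter weighted by the quenched surface tension, and $s^2$ is the variance per site of the free energy difference between the two phases. The resulting rate function for the empirical field is finite exactly where $h(\cdot|K^+)$ vanishes, and it is zero only at $K^+$. A second-order principle with the same speed is known for the massless Gaussian field \cite{BD}, where it comes from slowly decaying correlations. Here it comes from rare configurations of an independent disorder.

Most of the proof holds at all temperatures and field strengths. We stabilize a given arrangement of phases by an external field of size $\lambda/L$. Its mean free energy is that of a seam of reversed bonds, as in \cite{KC}, and this yields the surface tension. We then show that the fluctuation of this free energy is a sum of independent block variables, up to errors that are invisible at speed $L^{d-2}$. This is a moderate deviation counterpart of the central limit theorem of Aizenman and Wehr \cite{AW}. Weakness of the field is used only to verify two qualitative conditions, which say that there is order and that there are no intermediate profiles. For this we combine the field-flipping argument of \cite{DZ} with the coarse graining of \cite{Pi}, as was first done in \cite{DLX}, and apply them to three replicas.

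Section 2 contains notation and two comparison lemmas, and Section 3 states the results. Sections 4 and 5 treat the mean and the fluctuations of the free energy. Section 6 proves the large deviation principles under the two conditions. Section 7 verifies the conditions.

\section{Preliminaries}

\subsection{The model and its joint measures}

Throughout, $d\ge3$ and $\beta,\eps>0$. Lattice distances are in the supremum norm, and $\partial A$ is the edge boundary of $A\subset\Z^d$. For a subset $A$ of $\Z^d$ or $\R^d$ we put $\chi_A=1-2\cdot1_A$. The fields $\eta_x$ are i.i.d., symmetric, not identically zero, and take finitely many values in $[-1,1]$. Their law is $\PP$, with expectation $\EE$. Given an additional field $b=(b_x)$, the spins $\si_x=\pm1$ have the formal Hamiltonian
\[
-\beta\sum_{\langle xy\rangle}\si_x\si_y-\sum_x(\eps\eta_x+b_x)\si_x .
\]
We write $Z^\pm_U[\eta,b]$ and $\mu^\pm_U[\eta,b]$ for the partition function and the Gibbs measure in $U$ with $\pm$ boundary condition. We omit $b$ if $b=0$, and we omit $U$ for the limit $U\uparrow\Z^d$. A measure is \emph{Gibbs in $U$ for $[\eta,b]$} if it satisfies the corresponding DLR equation in $U$. For two such measures and any event $A$ depending on $\si_U$,
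\begin{equation}\label{bc}
\mu(A)\le e^{4\beta|\partial U|}\mu'(A).
\end{equation}

A \emph{joint Gibbs measure} is a measure $\PP(d\eta)\mu[\eta](d\si)$ where $\mu[\eta]$ is almost surely an infinite-volume Gibbs measure for $\eta$. We set
\[
K^\pm=\PP(d\eta)\mu^\pm[\eta](d\si),\qquad K_t=(1-t)K^++tK^-,\qquad m=K^+(\si_0)=-K^-(\si_0).
\]
Let $Q_r=[-r/2,r/2)^d$ and $\la_L=Q_L\cap\Z^d$. For translation invariant $K$, the relative entropy density is $h(K|K^+)=\lim_LL^{-d}h_{\la_L}(K|K^+)$, where $h_\la$ is the relative entropy of the marginals in $\la$. The limit exists by \cite{KLR}. With $\theta_x$ the shift, the \emph{empirical field} is
\[
\mathcal R_L=L^{-d}\sum_{x\in\la_L}\delta_{\theta_x(\si,\eta)} .
\]
Constants $c,C$ may depend on the model and on the macroscopic sets under discussion. They never depend on $L$ or on the auxiliary field strengths $a$ and $\lambda$.

\subsection{Profiles}

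Let $\X$ be the unit ball of $L^\infty(\R^d)$ with the weak$^*$ topology. It is compact and metrizable. The \emph{profile} of $\si$ at scale $L$ is the element $u_L(y)=\si_{\lfloor Ly\rfloor}$ of $\X$. The profile $u_E=m\chi_E$ describes the minus phase in $E$ and the plus phase outside. We write $\bar u(r)$ for the average of $u$ over $Q_r$. A neighborhood in $\X$ is \emph{determined by $Q$} if membership depends only on the restriction to $Q$.

We use the standard theory of sets of finite perimeter \cite{AFP}, and identify sets that agree almost everywhere. A continuous function $\tau$ on the unit sphere is extended to $\R^d$ by homogeneity of degree one. We put $P_\tau(E;Q)=\int_{\partial^*E\cap Q}\tau(n_E)\,d\mathcal H^{d-1}$ and $P_\tau(E)=P_\tau(E;\R^d)$.

\subsection{Two comparison lemmas}

For finite $T$, let $\bar d_T(\nu,\nu')$ be the least expected number of disagreements in $T$ over all couplings of $\nu$ and $\nu'$. An \emph{$R$-block} is a set $B=(Rz+[0,R)^d)\cap\Z^d$ with $z\in\Z^d$. Put $m_R=R^{-d}\sum_{x\in B}\EE\mu_B^+[\eta](\si_x)$. By the FKG inequality, $m_R\ge m$ and $m_R\to m$.

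\begin{lemma}\label{dom}
Let $T$ be a finite union of $R$-blocks, let $\chi:T\to\{\pm1\}$ be constant on blocks, and let $a\ge0$. Put
\[
\pi^{\chi,a}=\bigotimes_{B\subset T}\mu_B^{\chi_B}[\eta,a\chi_B],\qquad M=\sum_{x\in T}\chi_x\si_x .
\]
\begin{enumerate}
\item Suppose that $\nu$ is Gibbs in each block of $T$ for $[\eta,b]$, with $|b|\le a$. Then $\si\sim\nu$ and $\si'\sim\pi^{\chi,a}$ can be coupled so that $\chi\si\le\chi\si'$ on $T$. They then disagree at $\frac12(M(\si')-M(\si))$ sites of $T$.
\item $m|T|\le\EE\pi^{\chi,a}(M)\le(m_R+aR^d)|T|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reveal the blocks one at a time. Given the earlier blocks, the law of the next one is a mixture of finite-volume Gibbs measures. It therefore lies stochastically between $\mu_B^-[\eta,-a]$ and $\mu_B^+[\eta,a]$, which gives 1. Item 2 follows from the symmetry of $\PP$ and from $0\le\partial_a\mu_B^+[\eta,a](\si_x)\le R^d$.
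\end{proof}

For a positive function $D$, let $\rho^D$ be the probability measure proportional to $D\rho$.

\begin{lemma}\label{exch}
Let $V_1\subset\dots\subset V_w$ be finite sets whose inner vertex boundaries are disjoint and contained in $T$. Let $\rho,\rho'$ be Gibbs in $V_w$ for the same $[\eta,b]$, and let $D>0$ depend on $\si_{V_1}$ only. Then
\[
\log\rho'(D)-\log\rho(D)\le\frac{8d\beta}{w}\,\bar d_T(\rho,\rho'^D).
\]
\end{lemma}

\begin{proof}
Let $e^f$ be the density of $\rho'$ with respect to $\rho$ in $V_j$. By the DLR equations, $f$ depends only on the inner boundary $S_j$ of $V_j$, and flipping one spin changes it by at most $8d\beta$. Jensen's inequality gives $\rho(f)\le0$ and $\rho(D)=\rho'(De^{-f})\ge\rho'(D)\exp(-\rho'^D(f))$. Hence
\[
\log\rho'(D)-\log\rho(D)\le\rho'^D(f)-\rho(f)\le8d\beta\,\bar d_{S_j}(\rho,\rho'^D).
\]
Now average over $j$.
\end{proof}

\section{Second-order variational principle}

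\subsection{The rate function}

Two quantities enter the rate function. For a finite set $\Sigma$ of edges, called a \emph{seam}, put
\[
D_\Sigma=\exp\Big(-2\beta\sum_{\langle xy\rangle\in\Sigma}\si_x\si_y\Big),\qquad
\Psi_a(\Sigma,U)=-\EE\log\mu_U^+[\eta,a](D_\Sigma),\qquad \Psi_a(\Sigma)=\Psi_a(\Sigma,\Z^d).
\]
This is the mean cost of reversing the couplings on $\Sigma$ in a uniform field $a>0$. For a unit vector $n$, an \emph{$n$-cube} is a cube $S\subset\R^d$ with a face normal to $n$. If $y_0$ is its center, we put $H_S=\{y:(y-y_0)\cdot n<0\}$. For $E\subset\R^d$, let $\Sigma(E,S)$ be the set of edges of $\partial(E\cap\Z^d)$ with midpoint in $S$. Choose $n$-cubes $S_\ell$ of side $\ell$, and define the \emph{surface tension} by
\begin{equation}\label{tau}
\tau(n)=\lim_{a\downarrow0}\tau_a(n),\qquad \tau_a(n)=\limsup_{\ell\to\infty}\ell^{1-d}\Psi_a(\Sigma(H_{S_\ell},S_\ell)).
\end{equation}
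Next, for an $R$-block $B$ put
\begin{equation}\label{s2}
X_B=\log\frac{Z_B^-[\eta]}{Z_B^+[\eta]},\qquad s^2=\lim_{R\to\infty}R^{-d}\,\EE X_B^2 .
\end{equation}
We show in Sections 4 and 5 that both limits exist.

\begin{definition}
For $E$ of finite volume and finite perimeter, let $\V(E)$ be the set of $g\in L^2(\R^d)$ such that $E$ minimizes $P_\tau(F)-\int_Fg$ among all sets $F$ of finite volume and finite perimeter. Put
\[
I(u_E)=\frac1{2s^2}\inf_{g\in\V(E)}\|g\|_2^2,
\]
with $\inf\emptyset=\infty$, and put $I(u)=\infty$ for all other $u\in\X$.
\end{definition}

The elements of $\V(E)$ are known as variational mean curvatures of $E$; see \cite{Ba} for the isotropic case. The set $\V(E)$ is closed and convex. If it is not empty, it has a unique element $g_E$ of least norm.

At scale $L$ we use blocks of side $R=\lfloor L^{1/(2d)}\rfloor$. For a Borel set $E$, let $E^L$ be the union of the blocks $B$ such that $E$ fills more than half of $L^{-1}(B+[0,1)^d)$. The disorder acts on the macroscopic scale through the \emph{effective field}
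\[
W_L(E)=L^{1-d}\sum_{B\subset E^L}X_B\qquad(E\text{ bounded}).
\]

\subsection{Results}

We work under two conditions.

\medskip\noindent{\bf Condition C1.} $m>0$.

\medskip\noindent{\bf Condition C2.} Let $r$ be an even integer and $\kappa>0$. Suppose that $u\in\X$ does not agree on $Q_r$ with $u_E$ for any set $E$ of finite perimeter. Then $u$ has a neighborhood $\N$, determined by $Q_r$, such that for all large $L$
\[
\PP\Big(\mu^+_{\la_{rL}}[\eta](u_L\in\N)\le e^{-\kappa L^{d-1}}\Big)\ge\frac12 .
\]

\begin{theorem}\label{thmC}
Let $\beta_c$ be the critical inverse temperature of the pure Ising model on $\Z^d$. For every $\beta>\beta_c$ there is $\eps_0(d,\beta)>0$ such that C1 and C2 hold for $0<\eps\le\eps_0$.
\end{theorem}

\begin{theorem}\label{thmP}
Assume C1 and C2. Then $\tau$ is a norm, $0<s^2<\infty$, and the following hold.
\begin{enumerate}
\item Under $K^+$, the profile $u_L$ satisfies a large deviation principle in $\X$ with speed $L^{d-2}$ and good rate function $I$.
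\item Let $p_\tau$ be the $\tau$-perimeter of the Wulff crystal $\{y:y\cdot n\le\tau(n)\ \forall n\}$, scaled to volume one. For $0<|E|<\infty$,
\[
I(u_E)\ge\frac{p_\tau^2}{2s^2}\,|E|^{(d-2)/d},
\]
with equality exactly for the translates and dilates of the Wulff crystal.
\item Let $I(u_E)<\infty$, let $F$ be a bounded Borel set and let $\delta>0$. For all sufficiently small neighborhoods $\N$ of $u_E$,
\[
\lim_{L\to\infty}K^+\Big(\Big|W_L(F)-\int_Fg_E\Big|\ge\delta\ \Big|\ u_L\in\N\Big)=0 .
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thmV}
Assume C1 and C2.
\begin{enumerate}
\item A translation invariant measure $K$ has $h(K|K^+)=0$ if and only if $K=K_t$ for some $t\in[0,1]$.
\item Under $K^+$, the empirical field $\mathcal R_L$ satisfies a large deviation principle in the weak topology with speed $L^{d-2}$ and good rate function
\[
h_2(K|K^+)=\begin{cases}\min\{I(u_E):|E\cap Q_1|=t\}&\text{if }K=K_t,\ 0\le t\le1,\\ \infty&\text{otherwise.}\end{cases}
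\]
\item For $0\le t\le1$ we have $\frac{p_\tau^2}{2s^2}t^{(d-2)/d}\le h_2(K_t|K^+)<\infty$. The first inequality is an equality whenever a Wulff crystal of volume $t$ fits into $Q_1$. In particular, $h_2(K|K^+)=0$ if and only if $K=K^+$.
\end{enumerate}
\end{theorem}

\begin{remark}
Let $\gamma^+$ be the specification of $K^+$ used in \cite[Section 6]{KLR}. It is shown there that every $K$ consistent with $\gamma^+$ has $h(K|K^+)=0$, and that $K^-$ is not consistent with $\gamma^+$. Theorem \ref{thmV} therefore gives, for translation invariant $K$,
\[
K\text{ is consistent with }\gamma^+\quad\Longleftrightarrow\quad h_2(K|K^+)=0 .
\]
Both parts of the variational principle hold once $h$ is replaced by $h_2$.
\end{remark}

\begin{remark}
For the magnetization, the theorems give for all small $t>0$
\[
\lim_{L\to\infty}\frac1{L^{d-2}}\log K^+\Big(L^{-d}\sum_{x\in\la_L}\si_x\le(1-2t)m\Big)=-\frac{p_\tau^2}{2s^2}\,t^{(d-2)/d}.
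\]
\end{remark}

\begin{remark}
Theorems \ref{thmP} and \ref{thmV} apply wherever C1 and C2 hold, whatever the size of $\eps$. We do not determine that region. Condition C2 is meant to exclude, for instance, points where a third phase coexists with the two ordered ones.
\end{remark}

\section{Surface tension}

Nothing in this section uses C1 or C2. For small $a>0$ let $R(a)=\lceil a^{-1/(2d)}\rceil$ and $\zeta(a)=m_{R(a)}-m+aR(a)^d$. Then $a\le\zeta(a)$, and $\zeta(a)\to0$ as $a\to0$. Let $N_w(\Sigma)$ be the set of sites within distance $w$ of an endpoint of $\Sigma$.

\begin{lemma}\label{seam}
Let $U$ be finite or equal to $\Z^d$, and let $A\subset U$ be finite.
\begin{enumerate}
\item $|\Psi_a(\Sigma,U)-\Psi_a(\Sigma',U)|\le2\beta|\Sigma\triangle\Sigma'|$.
\item $|\Psi_a(\Sigma\triangle\partial A,U)-\Psi_a(\Sigma,U)|\le2a|A|$. For finite $U$,
\begin{equation}\label{gauge}
\Psi_a(\partial A,U)=\EE\log Z_U^+[\eta,a]-\EE\log Z_U^+[\eta,a\chi_A].
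\end{equation}
\item $\Psi_a(\partial A)$ is nonnegative, nondecreasing in $a$ and submodular in $A$.
\item If $a$ is small, $w\ge1$ and $U\supset N_w(\Sigma)$, then
\[
|\Psi_a(\Sigma,U)-\Psi_a(\Sigma)|\le e_w(\Sigma):=\frac Cw\Big(\zeta(a)|N_w(\Sigma)|+\frac{|\Sigma|}a\Big).
\]
\item If $a$ is small and the sets $N_{w+1}(\Sigma_i)$ are disjoint, then $|\Psi_a(\bigcup_i\Sigma_i)-\sum_i\Psi_a(\Sigma_i)|\le2\sum_ie_w(\Sigma_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For 1--3 it suffices to take $U$ finite. Item 1 is clear. Flipping both $\si$ and $\eta$ on $A$ preserves $\PP$, reverses the couplings on $\partial A$, and turns the field $a$ into $a\chi_A$. This gives 2.

The right side of (\ref{gauge}) vanishes at $a=0$. Its derivative in $a$ is
\[
\sum_{x\in U}\EE\big(\mu_U^+[\eta,a](\si_x)-\chi_A(x)\,\mu_U^+[\eta,a\chi_A](\si_x)\big).
\]
Each term is nonnegative, because $\mu_U^+[\eta,a\chi_A]$ lies between $\mu_U^-[\eta,-a]$ and $\mu_U^+[\eta,a]$ and $\PP$ is symmetric. By the FKG inequality, $\log Z^+_U[\eta,b]$ is supermodular in $b$. This gives 3.

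For $w\le1/a$, item 4 follows from item 1. So let $w>1/a\ge4R$, where $R=R(a)$. Let $T$ be the union of the $R$-blocks that meet $N_{w-R}(\Sigma)\setminus N_R(\Sigma)$. These blocks lie in $N_w(\Sigma)$ and contain no endpoint of $\Sigma$. Put $M=\sum_{x\in T}\si_x$ and $D=D_\Sigma$. Let $\rho$ be either $\mu_U^+[\eta,a]$ or $\mu^+[\eta,a]$. While the field on $T$ is lowered from $a$ to $0$, this measure keeps dominating $\mu^+[\eta]$. Thus $\EE\rho(M)\ge m|T|$ and $-\EE\log\rho(e^{-aM})\ge am|T|$. By Jensen's inequality and $|\log D|\le2\beta|\Sigma|$,
\[
\EE\rho^D(M)\ge-\frac1a\EE\log\rho^D(e^{-aM})\ge m|T|-\frac{4\beta|\Sigma|}a .
\]
By Lemma \ref{dom}, both $\rho$ and $\rho^D$ are within mean $\bar d_T$-distance $\frac12(\zeta(a)|T|+4\beta|\Sigma|/a)$ of $\pi^{1,a}$. Now apply Lemma \ref{exch}, in both directions, to the sets $N_j(\Sigma)$ with $R<j\le w-R$. This gives 4.

For 5, use 4 with $U=\bigcup_iN_w(\Sigma_i)$, for which $\mu_U^+[\eta,a]$ is a product over $i$.
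\end{proof}

We write $A_L\to E$ if the sets $A_L\subset\Z^d$ are finite and $L^{-1}(A_L+[0,1)^d)\to E$ in $L^1$.

\begin{proposition}\label{mean}
The limit (\ref{tau}) exists, and $\tau$ is continuous, even, nonnegative and convex. If $E$ is bounded with finite perimeter and $A_L\to E$, then
\[
\lim_{\lambda\to\infty}\limsup_{L\to\infty}\big|L^{1-d}\Psi_{\lambda/L}(\partial A_L)-P_\tau(E)\big|=0 .
\]
\end{proposition}

\begin{proof}
For an $n$-cube $S$ of side $\ell\ge1/a$ put $t_a(S)=\ell^{1-d}\Psi_a(\Sigma(H_S,S))$. Suppose that a set $E$ agrees with $H_S$ within distance $1$ of $S$, except at points within distance $b\ge1$ of $\partial H_S$. Then $\Sigma(E,S)$ differs from $\Sigma(H_S,S)$ by the boundary of a set of at most $Cb\ell^{d-1}$ sites and by at most $Cb\ell^{d-2}$ further edges. By items 1 and 2 of Lemma \ref{seam},
\begin{equation}\label{pert}
\big|\ell^{1-d}\Psi_a(\Sigma(E,S))-t_a(S)\big|\le Cab .
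\end{equation}
In the same way, a rigid motion that moves the points of $S$ by at most $b$ changes $t_a(S)$ by at most $Cab$.

\emph{Step 1: flat seams.} Let $S'$ be a much larger $n$-cube and let $\delta=(a\ell)^{-1/2}$. Cover $\partial H_{S'}\cap S'$, up to a fraction $C\delta$, by translates of $S$ centered on $\partial H_{S'}$ and at mutual distance at least $\delta\ell$. Each of them is a bounded shift of a lattice translate of $S$. We apply item 5 of Lemma \ref{seam} with $w$ of order $\delta\ell$, and item 1 to the uncovered part. This gives $|t_a(S')-t_a(S)|\le C(\delta+\zeta(a)+1/(\delta a\ell))$. Hence
\begin{equation}\label{flat}
|t_a(S)-\tau_a(n)|\le C\big(\zeta(a)+(a\ell)^{-1/2}\big).
\end{equation}
Rotating a cube with $a\ell=|n-n'|^{-2/3}$, we obtain $|\tau_a(n)-\tau_a(n')|\le C(\zeta(a)+|n-n'|^{1/3})$. By (\ref{pert}) we also have $|\tau_a(n)-\tau_a(-n)|\le C\zeta(a)$. So every sequence $a\to0$ has a subsequence along which $\tau_a$ converges uniformly to a continuous even function.

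\emph{Step 2: smooth sets.} Let $E$ be bounded with smooth boundary, and let $\tau$ be a limit as in Step 1. We claim that
\begin{equation}\label{smooth}
L^{1-d}\Psi_a(\partial(LE\cap\Z^d))\to P_\tau(E)
\end{equation}
when $a\to0$ along the corresponding subsequence and $\lambda=aL\to\infty$. Fix $\delta>0$ and put $r=\lambda^{-2/3}$. Divide $\partial E$ into nearly flat patches and lay a grid on each. For small $r$ this gives cubes $S_i$ of side $r$, at mutual distance at least $\delta r$, which cover $\partial E$ up to area $C\delta$. Each $S_i$ is centered at a point of $\partial E$ and is an $n_i$-cube for the outer normal $n_i$ at that point. Use items 1 and 5 of Lemma \ref{seam}, then (\ref{pert}) with $\ell=Lr$ and $b=C(Lr^2+1)$, and then (\ref{flat}). The left side of (\ref{smooth}) differs from $\sum_ir^{d-1}\tau_a(n_i)$ by at most
\[
C\Big(\delta+\zeta(a)+\frac1{\delta\lambda r}+\lambda r^2+(\lambda r)^{-1/2}\Big).
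\]
Since $\delta$ is arbitrary, (\ref{smooth}) follows.

\emph{Step 3: uniqueness of the limit.} Let $\tau$ and $\tau'$ be the limits along $a_k$ and $a_k'$. After passing to a subsequence, $a_k'<a_k$. Choose $L_k$ with $a_k'L_k\to\infty$. Monotonicity in $a$ and (\ref{smooth}) give $0\le P_{\tau'}(E)\le P_\tau(E)$ for smooth $E$, and the roles of $\tau$ and $\tau'$ can be exchanged. Taking for $E$ thin plates with rounded rims, we get $\tau=\tau'\ge0$.

\emph{Step 4: general sets.} Let $\varphi_\lambda^+(E)$ and $\varphi_\lambda^-(E)$ be the upper and lower limits of $L^{1-d}\Psi_{\lambda/L}(\partial A_L)$. By Lemma \ref{seam} they do not depend on the choice of $A_L\to E$. They are nondecreasing in $\lambda$ and $2\lambda$-Lipschitz for the distance $|E\triangle F|$. For smooth sets both increase to $P_\tau$, by (\ref{smooth}).

Let $f$ be a mollification of $1_E$ and let $F_t=\{f>t\}$. By Sard's theorem, $F_t$ is smooth for almost every $t$. We have
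\[
\varphi_\lambda^+(E)\le\int_0^1P_\tau(F_t)\,dt+2\lambda\|f-1_E\|_1,\qquad
\varphi_\lambda^-(E)\ge\int_0^1\varphi_\lambda^-(F_t)\,dt .
\]
The first inequality is the Lipschitz property. For the second, recall that the Lov\'asz extension of a submodular function is convex \cite{Lo}. Together with translation invariance, this gives $\Psi_a(\partial A)\ge\int_0^1\Psi_a(\partial\{p*1_A>t\})\,dt$ for every finitely supported probability $p$ on $\Z^d$. Take for $p$ the discretized mollifier and use Fatou's lemma.

By the coarea formula and Reshetnyak's continuity theorem, $\int_0^1P_\tau(F_t)\,dt=\int\tau(\nabla f)$ tends to $P_\tau(E)$ as the mollification is removed. So $\varphi_\lambda^\pm(E)\uparrow P_\tau(E)$.

Finally, $P_\tau=\sup_\lambda\varphi_\lambda^+$ is lower semicontinuous in $L^1$. Replacing a flat face by a fine zigzag gives $\tau(n+n')\le\tau(n)+\tau(n')$.
\end{proof}

\section{Fluctuations of the free energy}

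In this section and the next, $R=\lfloor L^{1/(2d)}\rfloor$ and $a=\lambda/L$. For every Borel set $E$, the rescaled sets $E^L$ converge to $E$ in $L^1_\loc$. If $E$ has locally finite perimeter, the relative isoperimetric inequality shows that $\partial E^L$ has $O(L^{d-1})$ edges in any fixed macroscopic cube. By Hoeffding's inequality, a sum $Y$ over the blocks of such a cube, with independent terms bounded by $CR^d$, satisfies
\begin{equation}\label{hoef}
{\rm Prob}\big(|Y-{\rm mean}|>\delta L^d\big)\le2\exp(-c\delta^2L^{d-1/2}).
\end{equation}

If $E\triangle F$ is bounded, we write $W_L(E,F)$, $P_\tau(E,F)$ and $g(E,F)$ for the differences $W_L(E)-W_L(F)$, $P_\tau(E)-P_\tau(F)$ and $\int_Eg-\int_Fg$. They are computed in any sufficiently large cube.

\subsection{The effective field}

\begin{lemma}\label{mdp}
The limit (\ref{s2}) exists and is finite. It is positive if $m>0$. In that case, for Borel sets with $E_i\triangle F_i$ bounded and for closed $\mathcal C\subset\R^k$,
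\[
\limsup_{L\to\infty}L^{2-d}\log\PP\big((W_L(E_i,F_i))_{i\le k}\in\mathcal C\big)\le-\inf\Big\{\frac{\|g\|_2^2}{2s^2}:(g(E_i,F_i))_{i\le k}\in\mathcal C\Big\}.
\]
\end{lemma}

\begin{proof}
We use the martingale decomposition of \cite{AW}. Let $\PP_0$ be the law of $\eta_0$, and let $\eta^t$ be $\eta$ with $\eta_0$ replaced by $t$. Put
\[
\Delta(\eta)=\eps\int\PP_0(d\eta_0')\int_{\eta_0}^{\eta_0'}\big(\mu^+[\eta^t](\si_0)-\mu^-[\eta^t](\si_0)\big)\,dt .
\]
The difference between $X_B$ and its average over $\eta_x$ is given by the same formula at $x$, with $\mu_B^\pm$ in place of $\mu^\pm$. It is bounded by $4\eps$, and its $L^2$ distance from $\Delta\circ\theta_x$ tends to zero as ${\rm dist}(x,B^c)\to\infty$. Revealing the fields in lexicographic order gives
\[
s^2=\EE\big[\EE(\Delta\,|\,\eta_y,\ y\le0)^2\big].
\]
If $m>0$, then with positive probability the integrand in $\Delta$ is positive for all $t$. Symmetrizing in $\eta_0$ and $\eta_0'$ gives $\EE(\eta_0\Delta)<0$, so $s^2>0$.

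The $X_B$ are i.i.d., symmetric, and bounded by $CR^{d-1}=o(L)$. Therefore
\[
L^{2-d}\log\EE\exp\Big(L^{d-2}\sum_it_iW_L(E_i,F_i)\Big)\to\frac{s^2}2\Big\|\sum_it_i(1_{E_i}-1_{F_i})\Big\|_2^2 .
\]
The G\"artner--Ellis theorem \cite{DeZ} gives the bound.
\end{proof}

\subsection{Free energy of an arrangement of phases}

\begin{definition}
A family of random variables $Y_{\lambda,L}$ is \emph{negligible} if for every $\delta>0$
\[
\lim_{\lambda\to\infty}\limsup_{L\to\infty}L^{2-d}\log\PP(|Y_{\lambda,L}|>\delta)=-\infty .
\]
\end{definition}

Given a cube $Q=Q_r$, we put
\[
M_E=\sum_{x\in Q^L}\chi_{E^L}(x)\si_x,\qquad G_E=\log Z^+_{Q^L}[\eta,a\chi_{E^L}].
\]
We write $\pi_E$ for the measure $\pi^{\chi,a}$ of Lemma \ref{dom} with $T=Q^L$ and $\chi=\chi_{E^L}$.

\begin{lemma}\label{leq}
Let $E$ have locally finite perimeter. Then $\mathcal D=L^{-d}\sup_\nu\bar d_{Q^L}(\nu,\pi_E)$ is negligible, where the supremum is over all $\nu$ that are Gibbs in $Q^L$ for $[\eta,a\chi_{E^L}]$.
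\end{lemma}

\begin{proof}
Let $Y=G_E-\log Z^+_{Q^L}[\eta]$. By Jensen's inequality and (\ref{bc}),
\[
a\nu(M_E)\ge-\log\nu(e^{-aM_E})\ge Y-CL^{d-1}.
\]
By the FKG inequality, $\EE(G_\emptyset-\log Z^+_{Q^L}[\eta])\ge am|Q^L|$. So (\ref{gauge}) and item 1 of Lemma \ref{seam} give $\EE Y\ge am|Q^L|-CL^{d-1}$. By the bounded differences inequality, $Y\ge\EE Y-\delta\lambda L^{d-1}$ except with probability $\exp(-c\delta^2\lambda^2L^{d-2})$. In that case
\[
\nu(M_E)\ge m|Q^L|-(\delta+C/\lambda)L^d\quad\text{for all }\nu .
\]
By Lemma \ref{dom} and (\ref{hoef}), $\pi_E(M_E)\le m|Q^L|+\delta L^d$ for large $L$, except with much smaller probability. Item 1 of Lemma \ref{dom} finishes the proof.
\end{proof}

\begin{proposition}\label{expand}
Let $E$ have finite perimeter and closure in the interior of $Q$. Then
\[
L^{1-d}(G_E-G_\emptyset)+P_\tau(E)-W_L(E)
\]
is negligible.
\end{proposition}

\begin{proof}
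Put $\chi=\chi_{E^L}$ and $Y_E=G_E-\sum_{B\subset Q^L}\log Z_B^{\chi_B}[\eta]$. Then
\[
G_E-G_\emptyset=Y_E-Y_\emptyset+L^{d-1}W_L(E).
\]
By (\ref{gauge}), $\EE(Y_\emptyset-Y_E)=\Psi_a(\partial E^L,Q^L)$. Apply item 4 of Lemma \ref{seam} with $w$ of order $L$, and then Proposition \ref{mean}. This shows that $L^{1-d}\EE(Y_\emptyset-Y_E)\to P_\tau(E)$ as $L\to\infty$ and then $\lambda\to\infty$. It remains to prove that $L^{1-d}(Y_E-\EE Y_E)$ is negligible; this includes the case $E=\emptyset$.

Changing $\eps\eta_x$ by $t$ changes the logarithm of a partition function by $\log(\cosh t+\langle\si_x\rangle\sinh t)$. Let $\nu=\mu^+_{Q^L}[\eta,a\chi]$. Then changing $\eta_x$ changes $Y_E$ by at most $C|\nu(\si_x)-\pi^{\chi,0}(\si_x)|$. Let $V$ be the sum over $x$ of the squares of these bounds. Then
\[
V\le CL^d(\mathcal D+aR^d).
\]
The exponential Efron--Stein inequality \cite[Theorem 2]{BLM} gives $\EE e^{t(Y_E-\EE Y_E)}\le\EE e^{2t^2V}$ for all real $t$. Take $t=\pm\kappa/L$ with $\kappa$ fixed. Since $\mathcal D$ is bounded and negligible,
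\[
\lim_{\lambda\to\infty}\limsup_{L\to\infty}L^{2-d}\log\EE\exp\big(C\kappa^2L^{d-2}(\mathcal D+aR^d)\big)=0 .
\]
By Chebyshev's inequality, the same iterated upper limit of $L^{2-d}\log\PP(|Y_E-\EE Y_E|>\delta L^{d-1})$ is at most $-\kappa\delta$. Let $\kappa\to\infty$.
\end{proof}

\subsection{Quenched probabilities}

The next proposition says that a profile is very unlikely as soon as some competitor has a lower energy in the effective field.

\begin{proposition}\label{comp}
Let $E,F$ have locally finite perimeter, with $E\triangle F$ bounded, and let $\delta,\kappa>0$. There is a neighborhood $\N$ of $u_E$ with the following property. For large $L$, outside an event of $\PP$-probability at most $e^{-\kappa L^{d-2}}$, every infinite-volume Gibbs measure $\mu$ for $\eta$ satisfies
\[
\mu(u_L\in\N)\le\exp\Big(-L^{d-1}\big(P_\tau(E,F)-W_L(E,F)-\delta\big)\Big).
\]
\end{proposition}

\begin{proof}
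Choose $Q=Q_r$ with $E\triangle F\subset Q_{r/3}$, and define $M_E$ and $M_F$ in $Q$. For $\lambda$ to be chosen, let
\[
\N=\Big\{u:\int_Q\chi_Eu>m|Q|-\frac\delta{8\lambda}\Big\}.
\]
For large $L$, the event $u_L\in\N$ implies $aM_E\ge(\lambda m|Q|-\delta/4)L^{d-1}$. By convexity and Lemma \ref{dom}, $\log\mu(e^{aM_F})\le a\pi_F(M_F)$. This is at most $(\lambda m|Q|+\delta/4)L^{d-1}$ outside an event controlled by (\ref{hoef}). Hence
\[
\log\mu(u_L\in\N)\le\log\frac{\mu(e^{aM_E})}{\mu(e^{aM_F})}+\frac\delta2L^{d-1}=-\log\rho(D)+\frac\delta2L^{d-1},
\]
where $\rho\propto e^{aM_E}\mu$ and $D=e^{a(M_F-M_E)}$.

Let $\rho'=\mu^+_{Q_{2r}^L}[\eta,a\chi_{(E\cap Q)^L}]$. Apply Lemma \ref{exch} to $cL$ concentric cubes between $\la_{rL/2}$ and $\la_{2rL/3}$, and let $T$ be the union of the blocks meeting their inner boundaries. We obtain
\[
-\log\rho(D)\le G_{E\cap Q}-G_{F\cap Q}+\frac CL\,\bar d_T(\rho,\rho'^D),
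\]
with $G$ taken in the cube $Q_{2r}$. The measure $\rho$ is Gibbs in $Q^L$ for $[\eta,a\chi_{E^L}]$, and $\rho'^D$ is Gibbs in $Q_{2r}^L$ for $[\eta,a\chi_{(F\cap Q)^L}]$. The product measures $\pi_E$ and $\pi_{F\cap Q}$ coincide on $T$. So $L^{-d}\bar d_T(\rho,\rho'^D)$ is negligible, uniformly in $\mu$, by Lemma \ref{leq}. Now use Proposition \ref{expand} and take $\lambda$ large.
\end{proof}

We also need a rough bound in the other direction.

\begin{lemma}\label{rough}
For every even integer $r$ there is a constant $C_r$ with the following property. If $E\subset Q_r$ has finite perimeter and $\N$ is a neighborhood of $u_E$ determined by $Q_r$, then
\[
\lim_{L\to\infty}\PP\Big(\mu^+_{\la_{rL}}[\eta](u_L\in\N)\ge e^{-(P_\tau(E)+C_r)L^{d-1}}\Big)=1 .
\]
\end{lemma}

\begin{proof}
Take $Q=Q_{2r}$, fix a large $\lambda$, and let $\nu=\mu^+_{Q^L}[\eta,a\chi_{E^L}]$. By (\ref{hoef}), under $\PP(d\eta)\pi_E(d\si)$ the profile converges in probability to $u_E$ on $Q$, and $L^{-d}M_E\to m|Q|$. By Lemmas \ref{dom} and \ref{leq}, with $\PP$-probability tending to one,
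\[
\nu\big(u_L\in\N,\ aM_E\le(\lambda m|Q|+1)L^{d-1}\big)\ge\tfrac12 .
\]
In that case
\[
\log\mu^+_{Q^L}[\eta](u_L\in\N)\ge(G_E-G_\emptyset)+(G_\emptyset-\log Z^+_{Q^L}[\eta])-(\lambda m|Q|+1)L^{d-1}-\log2 .
\]
The first bracket is at least $-(P_\tau(E)+1)L^{d-1}$ with probability tending to one, by Proposition \ref{expand} and $\EE W_L(E)^2=O(L^{2-d})$. The second has mean at least $am|Q^L|$ and variance $O(L^d)=o(L^{2(d-1)})$. Finally, (\ref{bc}) lets us replace $\mu^+_{Q^L}$ by $\mu^+_{\la_{rL}}$.
\end{proof}

\section{Proofs of the large deviation principles}

In this section we assume C1 and C2.

\subsection{The variational problem}

We first check that $\tau$ is a norm. Suppose that $\tau(n)=0$ for a unit vector $n$. The laminates $E_j=Q_2\cap\{y:\sin(j\,n\cdot y)>0\}$ then have bounded $P_\tau$, and $u_{E_j}\to0$ weakly on $Q_2$. Since $m>0$, Condition C2 applies to $u=0$. For $\kappa>C_2+\sup_jP_\tau(E_j)$ it contradicts Lemma \ref{rough}.

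For $E$ of locally finite perimeter, let $\V_\loc(E)$ be the set of $g\in L^2(\R^d)$ such that $P_\tau(E,F)\le g(E,F)$ for all $F$ of locally finite perimeter with $E\triangle F$ bounded. Put $I_\loc(u_E)=\inf\{\|g\|_2^2/(2s^2):g\in\V_\loc(E)\}$, and $I_\loc=\infty$ elsewhere.

\begin{lemma}\label{geo}
\begin{enumerate}
\item There are constants $c_1,C_1>0$ such that, if $g\in\V_\loc(E)$ and $|E\cap Q_{r_0}|>(C_1\|g\|_2)^{2d/(d-2)}$, then $|E\cap Q_r|\ge c_1(r-r_0)^d$ for all $r>r_0$.
\item If $|E|<\infty$ and $\V_\loc(E)\ne\emptyset$, then $E$ has finite perimeter. For $E$ of finite volume and finite perimeter, $\V_\loc(E)=\V(E)$.
\item $I_\loc$ and $I$ are lower semicontinuous.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g\in\V_\loc(E)$ and compare $E$ with $(F\cap Q_r)\cup(E\setminus Q_r)$. For almost every $r$,
\begin{equation}\label{cut}
P_\tau(E;Q_r)\le P_\tau(F;Q_r)+C\mathcal H^{d-1}\big((E\triangle F)\cap\partial Q_r\big)+\int_{Q_r}g(1_E-1_F).
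\end{equation}
Take $F=\emptyset$ and put $v(r)=|E\cap Q_r|$. The isoperimetric inequality gives
\[
v^{1-1/d}\le C\big(v'+\|g\|_2\,v^{1/2}\big).
\]
Since $1-1/d>1/2$, the last term can be absorbed once $v$ exceeds the stated threshold. Then $v'\ge cv^{1-1/d}$, which gives 1.

If $E$ and $F$ have finite volume, the middle term of (\ref{cut}) tends to zero along a sequence $r\to\infty$. This gives 2; the inclusion $\V(E)\subset\V_\loc(E)$ is clear.

For 3, let $u_{E_j}\to u$, and let $g_j\in\V_\loc(E_j)$ be bounded in $L^2$. By (\ref{cut}) with $F=\emptyset$, the perimeters of $E_j$ are locally bounded. Along a subsequence, $E_j\to E$ in $L^1_\loc$, $g_j\to g$ weakly, and $\mathcal H^{d-1}((E_j\triangle E)\cap\partial Q_r)\to0$ for almost every $r$. Thus $u=u_E$. Since $\tau$ is convex, $P_\tau$ is lower semicontinuous in open sets. Passing to the limit in (\ref{cut}) for large $r$ gives $g\in\V_\loc(E)$. If the $E_j$ have finite volumes, these are bounded by item 1, so $|E|<\infty$.
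\end{proof}

\subsection{Upper bound}

\begin{lemma}\label{upper}
For every joint Gibbs measure $K$ and every closed set $\mathcal C\subset\X$,
\[
\limsup_{L\to\infty}L^{2-d}\log K(u_L\in\mathcal C)\le-\inf_{\mathcal C}I_\loc .
\]
\end{lemma}

\begin{proof}
By compactness it suffices to find, for $0\le\kappa<I_\loc(u)$, a neighborhood $\N$ of $u$ with $\limsup L^{2-d}\log K(u_L\in\N)\le-\kappa$.

Suppose first that $u$ is not of the form $u_E$ with $E$ of locally finite perimeter. Then C2 applies for some $r$. Take its neighborhood $\N$ for a large constant $\kappa'$. Changing one field changes $\log\mu^+_{\la_{rL}}[\eta](u_L\in\N)$ by at most $4\eps$. The bounded differences inequality and (\ref{bc}) give
\[
K(u_L\in\N)\le\exp(-c\kappa'^2L^{d-2})+\exp\big((C-\kappa'/2)L^{d-1}\big)
\]
for large $L$, which suffices.

Now let $u=u_E$. The ball $\{\|g\|_2^2\le2s^2\kappa\}$ is weakly compact and disjoint from $\V_\loc(E)$. So there are $\delta>0$ and finitely many competitors $F_i$ such that every $g$ in the ball satisfies $P_\tau(E,F_i)-g(E,F_i)>2\delta$ for some $i$. By Lemma \ref{mdp}, the same holds with $W_L$ in place of $g$, except with probability $\exp(-(\kappa-o(1))L^{d-2})$. Intersect the neighborhoods given by Proposition \ref{comp} for the pairs $E,F_i$. Outside the exceptional events, the quenched probability of this neighborhood is at most $e^{-\delta L^{d-1}}$.
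\end{proof}

The function $I_\loc$ vanishes at the constant profile $-m$ and at half-spaces. To exclude these for $K^+$ we use the behavior at infinity. Fix $0<\delta_0<2^{1-d}mc_1$.

\begin{lemma}\label{infty}
There is $c_0>0$ such that $K^+(\bar u_L(1)\le m-\delta_0)\le e^{-c_0L^{d-2}}$ for all large $L$.
\end{lemma}

\begin{proof}
Let $\mathcal C=\{u:\bar u(1)\le m-\delta_0\le\bar u(2)\}$. Suppose that $u\in\mathcal C$ and $I_\loc(u)=0$. Then $u=u_E$ with $0\in\V_\loc(E)$ and $|E\cap Q_1|>0$. Lemma \ref{geo} gives $|E\cap Q_2|\ge c_1$, so $\bar u(2)<m-\delta_0$, a contradiction. Thus $\min_{\mathcal C}I_\loc>0$, and Lemma \ref{upper} gives $K^+(u_L\in\mathcal C)\le e^{-cL^{d-2}}$ for large $L$.

Since $\bar u_L(2)=\bar u_{2L}(1)$, we have for every $n$
\[
K^+(\bar u_L(1)\le m-\delta_0)\le\sum_{j=0}^{n-1}K^+(u_{2^jL}\in\mathcal C)+K^+(\bar u_{2^nL}(1)\le m-\delta_0).
\]
The variable $\bar u_L(1)$ has mean $m$. By Lemma \ref{dom} and (\ref{hoef}), it exceeds $m+\delta$ with probability tending to zero, for every $\delta>0$. It therefore converges to $m$ in probability, and the last term disappears as $n\to\infty$.
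\end{proof}

We can now prove the upper bound in Theorem \ref{thmP}. By Lemma \ref{geo}, $I$ and $I_\loc$ differ only at profiles $u_E$ with $|E|=\infty$ and $I_\loc(u_E)<\infty$. For such a profile, item 1 of that lemma shows that $\{u:\bar u(r)<m-\delta_0\}$ is a neighborhood of $u_E$ for all large integers $r$. By Lemma \ref{infty} at scale $rL$, its $K^+$-probability is at most $\exp(-c_0r^{d-2}L^{d-2})$. Since $r$ is arbitrary, the upper bound holds for $K^+$ with $I$ in place of $I_\loc$.

\subsection{Lower bound}

Let $g_0\in\V(E)$ and put $g=g_0-\alpha e^{-|y|}\chi_E$ with $\alpha>0$. Then $E$ is the only minimizer of $P_\tau(F)-\int_Fg$. Let $g_B$ be the average of $g\,1\{|g|\le\log L,\ |y|\le\log L\}$ over the rescaled block $B$. Define
\[
\PP_L(d\eta)\propto\exp\Big(\frac1{s^2L}\sum_Bg_BX_B\Big)\PP(d\eta),\qquad \tilde K_L=\PP_L(d\eta)\mu^+[\eta](d\si).
\]
The blocks remain independent, and $g_BX_B/L\to0$ uniformly. So $X_B$ has mean $(1+o(1))g_BR^d/L$ and variance $O(R^d)$ under $\PP_L$. It follows that $W_L(F,F')\to g(F,F')$ in $\PP_L$-probability whenever $F\triangle F'$ is bounded. It also follows that the relative entropy of $\tilde K_L$ with respect to $K^+$ is
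\[
H_L=\Big(\frac{\|g\|_2^2}{2s^2}+o(1)\Big)L^{d-2}.
\]
For every event $A$ we have the entropy inequality
\begin{equation}\label{ent}
\tilde K_L(A)\log\frac1{K^+(A)}\le H_L+\log2 .
\end{equation}

Let $\mathcal O\ni u_E$ be open. We claim that $\tilde K_L(u_L\in\mathcal O)\to1$. Fix $\kappa$, and choose a neighborhood of each $u\notin\mathcal O$ as follows. If $I(u)=\infty$, the upper bound provides one of $K^+$-probability at most $e^{-\kappa L^{d-2}}$. Otherwise $u=u_F$ with $|F|<\infty$ and $F\ne E$, so that $g\notin\V(F)=\V_\loc(F)$. Pick $F'$ with $3\delta:=P_\tau(F,F')-g(F,F')>0$, and take the neighborhood from Proposition \ref{comp}. Its quenched probability is at most $e^{-\delta L^{d-1}}$, unless $W_L(F,F')>g(F,F')+\delta$ or the exceptional event of that proposition occurs.

Finitely many of these neighborhoods cover $\X\setminus\mathcal O$. The neighborhoods of the first kind and the exceptional events have total $K^+$-probability $O(e^{-\kappa L^{d-2}})$. By (\ref{ent}),
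\[
\limsup_{L\to\infty}\tilde K_L(u_L\notin\mathcal O)\le\frac{\|g\|_2^2}{2s^2\kappa}.
\]
Letting $\kappa\to\infty$ proves the claim. Now (\ref{ent}) with $A=\{u_L\in\mathcal O\}$ gives $\liminf L^{2-d}\log K^+(u_L\in\mathcal O)\ge-\|g\|_2^2/(2s^2)$. Let $\alpha\to0$. This completes item 1 of Theorem \ref{thmP}.

\begin{proof}[Proof of items 2 and 3 of Theorem \ref{thmP}]
Wulff's inequality states that $P_\tau(F)\ge p_\tau|F|^{1-1/d}$, with equality only for translates and dilates of the Wulff crystal \cite{FM}. If $g\in\V(E)$, comparison with $\emptyset$ gives $P_\tau(E)\le\|g\|_2|E|^{1/2}$. This proves the inequality in item 2, and shows that equality forces $E$ to be a Wulff crystal. Conversely, let $E$ be one, and put $g=p_\tau|E|^{-1/d}1_E$. For every $F$,
\[
P_\tau(F)\ge p_\tau|F\cap E|^{1-1/d}\ge\int_Fg,
\]
with equality for $F=E$. So $g\in\V(E)$, and equality holds.

For item 3, the set of $g\in\V(E)$ with $|\int_F(g-g_E)|\ge\delta$ is weakly closed and does not contain $g_E$. It is therefore disjoint from a ball $\{\|g\|_2^2\le2s^2\kappa\}$ with $\kappa>I(u_E)$. Repeat the last paragraph of the proof of Lemma \ref{upper} with this additional constraint. For small $\N$ it gives
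\[
K^+\Big(u_L\in\N,\ \Big|W_L(F)-\int_Fg_E\Big|\ge\delta\Big)\le e^{-(\kappa-o(1))L^{d-2}} .
\]
Divide by the lower bound for $K^+(u_L\in\N)$.
\end{proof}

\subsection{The empirical field}

\begin{proof}[Proof of Theorem \ref{thmV}]
Let $t(u)$ be the number $(m-\bar u(1))/(2m)$, truncated to $[0,1]$. It is continuous in $u$, and $t(u_E)=|E\cap Q_1|$. We claim that for every joint Gibbs measure $K$, every local function $f$ and every $\delta>0$,
\begin{equation}\label{equiv}
\lim_{L\to\infty}L^{2-d}\log K\big(|\mathcal R_L(f)-K_{t(u_L)}(f)|>\delta\big)=-\infty .
\end{equation}
By compactness and Lemma \ref{upper}, it suffices to prove this on a small neighborhood of each $u_E$. Use Lemma \ref{dom} with $T=Q_2^L$, $\chi=\chi_{E^L}$ and $a=0$. It couples $\si$ with a configuration $\si'$ such that $(\si',\eta)$ has independent blocks. If $\int_{Q_2}\chi_Eu_L>m|Q_2|-\delta'$, then $\si$ and $\si'$ disagree at no more than $\delta'L^d$ sites of $T$, outside an event controlled by (\ref{hoef}). Since $R\to\infty$, the mean of $\mathcal R_L(f)$ evaluated at $(\si',\eta)$ tends to $K_{t(u_E)}(f)$. The translates of $f$ that meet two blocks contribute $O(1/R)$, and (\ref{hoef}) applies to the others. Taking $\delta'$ and the neighborhood small proves (\ref{equiv}).

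Item 2 follows from (\ref{equiv}), Theorem \ref{thmP} and the contraction principle \cite{DeZ}. Item 3 follows from item 2 of Theorem \ref{thmP}, because a suitable translate of a large Wulff crystal meets $Q_1$ in any prescribed volume $t\in[0,1]$.

We turn to item 1. By (\ref{bc}), $h(K_t|K^+)=0$. Conversely, let $h(K|K^+)=0$. The $\eta$-marginal of $K$ has zero relative entropy density with respect to the product measure $\PP$, so it equals $\PP$. Let $U\subset U'$ be cubes such that $U'$ contains all neighbors of $U$. Consider the $K$-conditional law of $\si_U$ given all other variables in $U'$, and let $J$ be its mean relative entropy with respect to the finite-volume Gibbs kernel. Pack $n\ge cL^d$ disjoint translates of $U'$ into $\la_L$. Under $K^+$, the spins in the corresponding translates of $U$ are conditionally independent given the other variables in $\la_L$, and they follow these kernels. The chain rule, superadditivity and convexity of relative entropy give $h_{\la_L}(K|K^+)\ge nJ$. So $J=0$, and letting $U'\uparrow\Z^d$ shows that $K$ is a joint Gibbs measure.

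Now (\ref{equiv}) and translation invariance give $K(f)=K(\mathcal R_L(f))=K_{t_L}(f)+o(1)$, where $t_L=K(t(u_L))$. Any limit point $t$ of $t_L$ satisfies $K=K_t$.
\end{proof}

\section{Weak fields at all subcritical temperatures}

We now prove Theorem \ref{thmC}. Fix $\beta>\beta_c$. In Sections 7.1 and 7.2, constants depend only on $d$.

\subsection{Setup}

Let $\bP$ be the Edwards--Sokal coupling $(\om,\si)$ of the plus state of the pure model. Thus $\om$ has the FK--Ising law, its infinite cluster has spin $+1$, and its finite clusters have independent fair spins. We use three known facts, valid for $d\ge3$ and $\beta>\beta_c$.
\begin{itemize}
\item[(a)] With probability tending to one as $k\to\infty$, the restriction of $\om$ to a cube of side $5k$ has exactly one cluster of diameter at least $k$ (\cite[Theorem 3.1]{Pi} together with \cite{Bo05}).
\item[(b)] For an edge at the center of a cube of side $k$, the probabilities of being open under wired and free boundary conditions differ by $o(k^{-p})$ for every $p$ \cite[Proposition 1.5]{DGR}.
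\item[(c)] The covariance of $\si_x$ and $\si_y$ under $\bP$ decays exponentially in $|x-y|$ \cite[Theorem 1.1]{DGR}.
\end{itemize}
For a cube $\la$ put
\[
Z(\eta)=\bP\big(e^{\eps\sum_{x\in\la}\eta_x\si_x}\big),\qquad \bP^\eta=Z(\eta)^{-1}e^{\eps\sum_{x\in\la}\eta_x\si_x}\,\bP .
\]
The spin marginal of $\bP^\eta$ is Gibbs in $\la$ for $\eta$. We take three independent replicas $(\om^i,\si^i)$, and write $\bP_3$ and $\bP_3^\eta$ for their joint laws.

An \emph{$ij$-cluster} is a component of the graph with vertex set $\{x:\si^i_x\ne\si^j_x\}$ whose edges are those open in $\om^i$ or in $\om^j$. The difference $\si^i-\si^j$ is constant on it. Exchange the two replicas on the sites of a finite $ij$-cluster and on all edges touching it. This preserves the Edwards--Sokal constraints, the weights and the graph. Consequently:
\begin{equation}\label{swap}
\text{given the $ij$-clusters, the signs of $\si^i-\si^j$ on the finite ones are i.i.d.\ and fair.}
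\end{equation}
This is a form of cluster swapping \cite{Sh,AHP}. In a finite cube with plus boundary condition, it shows that $x$ and $y$ lie in the same $ij$-cluster with probability $\frac12{\rm Cov}(\si_x,\si_y)$.

Fix a large integer $k$. A \emph{cell} $z\in\Z^d$ stands for the $k$-block $B_0(z)=(kz+[0,k)^d)\cap\Z^d$. We write $B_j(z)$ for the union of the cells within distance $j$ of $z$. Two cells are adjacent if their distance is one, and connectedness of sets of cells refers to this adjacency.

A cell $z$ is \emph{regular} if each $\om^i$, restricted to $B_2(z)$, has exactly one cluster of diameter at least $k$, and this cluster meets $B_0(z)$. The spin of that cluster is the \emph{label} $\phi^i(z)$. Adjacent regular cells have equal labels, because the large cluster of one contains a path of diameter at least $k$ in the box $B_2$ of the other. A regular cell is \emph{good} if, for all $i\ne j$, there is no path in $B_1(z)$ from $B_0(z)$ to the outermost layer of $B_1(z)$ such that
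\begin{itemize}
\item each of its edges is open in $\om^i$ or in $\om^j$, and
\item $\phi^i(z)\si^i_x\ne\phi^j(z)\si^j_x$ at each of its sites.
\end{itemize}
Cells that are not good are \emph{bad}.

If $z$ is regular, every site of $B_1(z)$ outside the large cluster lies in a cluster of the whole configuration $\om^i$ that is contained in $B_2(z)$. Let $q_z$ be the probability that $z$ is bad when these small clusters receive independent fair signs. Put $q_z=1$ if $z$ is not regular. Then $q_z$ depends only on the three edge configurations in $B_2(z)$. It does not depend on the labels.

Under $\bP_3$, with probability tending to one as $k\to\infty$, the set $B_0(z)$ meets all three infinite clusters. By (a), the cell is then regular with labels $+1$, up to an event of vanishing probability. By (\ref{swap}) and (c), it is good with probability tending to one. So $\bP_3(q_z)\to0$. By (b) and monotone coupling, the mean of $q_z$ is at most some $\delta_k\to0$, uniformly over FK boundary conditions on $B_3(z)$ for the three replicas.

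Any finite set $\Gamma$ of cells has a subset $\Gamma'$ with mutual distances at least $8$ and $|\Gamma'|\ge15^{-d}|\Gamma|$. Consider three independent FK measures in $\bigcup_{z\in\Gamma}B_3(z)$, with arbitrary boundary conditions. By the domain Markov property,
\begin{equation}\label{prod}
\text{the mean of }\prod_{z\in\Gamma'}q_z\text{ is at most }\delta_k^{|\Gamma|/15^d}.
\end{equation}

A \emph{contour} is a connected component of the set of cells within distance $6$ of a bad cell. Its \emph{hull} is its union with the finite components of its complement. Its \emph{rim} is the set of cells outside it and adjacent to it. Hulls are nested or disjoint. Rim cells lie in no contour, so they are at distance at least $7$ from all bad cells. For large $k$, (\ref{prod}) and the Peierls argument show that almost surely all contours are finite and each cell lies in finitely many hulls. This holds under $\bP_3$, and hence under $\bP_3^\eta$.

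The part of the rim of a contour $\gamma$ that lies in one component of the complement of $\gamma$ is connected \cite[Lemma 2]{Ti}. It therefore has constant labels. On each such component, let $\chi_\gamma^i$ be the product of this label and the label of the exterior part of the rim. Put $\chi^i_\gamma=1$ on $\gamma$. Then $\chi_\gamma^i=1$ outside the hull, and
\begin{equation}\label{label}
\phi^i(z)=\prod_\gamma\chi_\gamma^i(z)\quad\text{for every cell $z$ in no contour.}
\end{equation}
Indeed, the ratio of the two sides is the same at adjacent cells and on the whole rim of each contour, so it is constant. The infinite cluster of $\om^i$ meets a cell that lies in no hull, and there both sides equal $+1$.

\subsection{The contour estimate}

Let $\mathcal B_n$ be the event that some family of contours, of total size $n$, is contained in a connected set of at most $2n$ cells that contains the cell $0$.

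\begin{proposition}\label{peierls}
There are $k$ and $\eps_0>0$, depending only on $d$ and $\beta$, such that for $\eps\le\eps_0$ and every $\la$,
\[
\PP\big(\bP_3^\eta(\mathcal B_n)\le10^{-n}\text{ for all }n\ge1\big)\ge0.9 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: flipping.} Fix a possible finite family of contours $\gamma$, the set $\Gamma$ of their bad cells, and the labels on their rims. These data determine $\chi^i=\prod_\gamma\chi_\gamma^i$. Let $\mathcal A$ be the local event that all cells of $\Gamma$ are bad and that the rim cells are regular with the prescribed labels. Let $V_\gamma$ be the set of sites in the cells of $\gamma$, let $V=\bigcup_\gamma V_\gamma$, and let $U=\bigcup_{z\in\Gamma}B_3(z)\subset V$. We claim that
\begin{equation}\label{flip}
\bP_3^\eta(\mathcal A)\le\delta_k^{|\Gamma|/15^d}\,e^{6\eps|V|}\prod_{i=1}^3\frac{Z(\chi^i\eta)}{Z(\eta)} .
\end{equation}
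We may work in a large cube with plus boundary condition and pass to the limit. Remove the field in $V$, at the cost of a factor $e^{\eps|V|}$ for each replica.

Let $\om^{\rm in}$ be the configuration of the edges with both ends in $U$, and $\om^{\rm out}$ that of the other edges. Call a cluster of $\om^{\rm out}$ \emph{anchored} if it is not contained in $V$. The \emph{outer data} of a replica are $\om^{\rm out}$ and the spins of the anchored clusters. They determine the remaining field energy and all conditions on the rims.

Fix the outer data, and sum over $\om^{\rm in}$ and over the spins of the clusters of $\om$ that contain no anchored site. Summing over the small clusters replaces the condition that the cells of $\Gamma'$ are bad by the factor $\prod_{z\in\Gamma'}q_z$. Next, drop the constraint that anchored clusters of opposite spin remain unconnected. What is left is an unnormalized FK measure on $\om^{\rm in}$ in which all anchored clusters are wired together. Call its total mass $\Xi(\om^{\rm out})$. By (\ref{prod}), the sum is at most $\delta_k^{|\Gamma|/15^d}\prod_i\Xi(\om^{i,\rm out})$.

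We now flip the outer data, one replica at a time, and omit the index $i$. Let $\mathcal K$ be a cluster of $\om^{\rm out}$. Then $\chi_\gamma$ is constant on $\mathcal K\setminus V_\gamma$. To see this, consider an excursion of an open path through $V_\gamma$, from one rim cell to another. If its diameter is less than $k$, the two cells are equal or adjacent. Otherwise the path belongs to the large clusters of both cells. In either case the two labels agree.

So $\chi$ has a single value $\chi(\mathcal K)$ on $\mathcal K\setminus V$ for each anchored cluster. Multiply the spin of $\mathcal K$ by this value. This is an injective map on outer data that respects the boundary condition. It turns the field energy for $\eta$ into the field energy for $\chi\eta$.

An anchored cluster that meets $U\cap V_\gamma$ contains a path of diameter at least $k$ ending in a rim cell of $\gamma$. Its spin is therefore the label of that cell. After the flip, its spin is the label of the exterior rim of $\gamma$, multiplied by the constant value on $\gamma$ of $\prod_{\gamma'\ne\gamma}\chi_{\gamma'}$. Thus all anchored clusters meeting $U\cap V_\gamma$ have the same spin after the flip. Distinct sets $V_\gamma$ are not adjacent, so no constraint on $\om^{\rm in}$ remains. Hence $\Xi(\om^{\rm out})$ is exactly the total weight of all completions of the flipped data. Summing over the outer data and restoring the field in $V$ gives (\ref{flip}).

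\emph{Step 2: the cost of flipping the field.} This step follows \cite{FFS,DZ}. Let $\mathcal S_n$ be the family of finite sets $A$ of cells with the following property: some connected set of at most $2n$ cells contains $0$ and an endpoint of every edge of $\partial A$. Put $\Theta_A=\log Z(\chi_A\eta)-\log Z(\eta)$. Given the fields outside $A\triangle A'$, the difference $\Theta_A-\Theta_{A'}$ is an odd function of the remaining fields, with differences bounded by $4\eps$. So the process $\Theta$ has sub-Gaussian increments for the metric $C\eps k^{d/2}|A\triangle A'|^{1/2}$.

For dyadic $r\ge1$, tile the lattice of cells by cubes of side $r$, and let $A^{(r)}$ be the union of those that are more than half filled by $A$. By the relative isoperimetric inequality, $|A\triangle A^{(r)}|\le Crn$. For the same reason the boundary of $A^{(r)}$ consists of at most $Cnr^{1-d}$ faces, each within distance $Cr$ of the connected set. List these faces in the order of a tour of that set starting at $0$. The successive displacements have total length at most $Cn$. Counting such lists shows that $A^{(r)}$ takes at most $\exp(Cnr^{1-d}\log2r)$ values. Dudley's entropy integral is therefore at most
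\[
C\eps k^{d/2}\sum_{r\text{ dyadic}}\sqrt{rn}\,\sqrt{nr^{1-d}\log2r}\le C\eps k^{d/2}n,
\]
because $d\ge3$. Also $|A|\le Cn^{d/(d-1)}$ on $\mathcal S_n$. If $\eps k^{d/2}$ is small, the tail form of Dudley's bound \cite[Theorem 8.1.6]{Ve} gives
\[
\PP\Big(\max_{A\in\mathcal S_n}\Theta_A>n\Big)\le2\exp\big(-c\,n^{(d-2)/(d-1)}/(\eps^2k^d)\big).
\]
For small $\eps$, these probabilities sum to at most $0.1$.

\emph{Step 3: summation.} Suppose that $\max_{A\in\mathcal S_n}\Theta_A\le n$ for all $n$. The event $\mathcal B_n$ is covered by at most $C^n$ events $\mathcal A$. Each of them has $|\Gamma|\ge13^{-d}n$, $|V|=k^dn$ and $\{\chi^i=-1\}\in\mathcal S_n$. By (\ref{flip}),
\[
\bP_3^\eta(\mathcal B_n)\le\big(C\delta_k^{c}\,e^{6\eps k^d+3}\big)^n .
\]
Choose $k$ large, and then $\eps_0$ small.
\end{proof}

\subsection{Verification of the conditions}

We keep this $k$ and take $\eps\le\eps_0$.

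\begin{proof}[Proof of C1]
If the cell $0$ lies in the hull of a contour of size $n$, then $\mathcal B_n$ occurs. By Proposition \ref{peierls} and (\ref{label}), the cell $0$ has label $+1$ in the first replica with averaged probability at least $0.9\cdot\frac89=0.8$, for every $\la$. Suppose that $m=0$. Then the Gibbs measure is almost surely unique. So the averaged law of $(\om^1,\si^1)$ converges, as $\la\uparrow\Z^d$, to a law invariant under the spin flip. Under that law the label $+1$ has probability at most $\frac12$, a contradiction.
\end{proof}

\begin{proof}[Proof of C2]
Let $\la=\la_{rL}$. Call a contour \emph{large} if its hull has at least $L^{3/4}$ cells, and \emph{small} otherwise. By the isoperimetric inequality, a large contour has at least $cL^{1/2}$ cells. Let $N$ be the total size of the large contours that meet $\la$. Put $\bar\chi^i=\prod_{\gamma\text{ large}}\chi^i_\gamma$.

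\emph{Step 1: the large contours have total size of surface order.} Any $j$ cells meeting $\la$ can be joined to the origin by a connected set of at most $CLj^{1-1/d}$ cells: attach them to a comb of parallel lines with spacing of order $Lj^{-1/d}$. There are at most $CNL^{-1/2}$ large contours meeting $\la$. Since $d\ge3$, joining them costs at most $N$ cells once $N\ge\kappa''L^{d-1}$ with $\kappa''$ large. Then $\mathcal B_N$ occurs. So on the event of Proposition \ref{peierls}, for all large $\kappa''$,
\begin{equation}\label{N}
\bP_3^\eta(N\ge\kappa''L^{d-1})\le e^{-\kappa''L^{d-1}} .
\end{equation}

\emph{Step 2: equal signs force small $ij$-clusters.} Let $z$ be a cell in no large contour, with $\bar\chi^i(z)=\bar\chi^j(z)$. We show that, for large $L$, every $ij$-cluster meeting $B_0(z)$ has at most $L^{4/5}$ sites.

If $z$ lies in the hull of no small contour, then $z$ is good, and $\phi^i(z)=\phi^j(z)$ by (\ref{label}). The cluster then stays in $B_1(z)$. Otherwise, let $\gamma$ be the outermost small contour whose hull contains $z$. This hull contains no large contour. A cell $z'$ of the exterior rim of $\gamma$ lies in the hull of no small contour, since such a hull would contain that of $\gamma$. By (\ref{label}),
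\[
\phi^i(z')=\bar\chi^i(z)=\bar\chi^j(z)=\phi^j(z').
\]
As $z'$ is good, an $ij$-cluster meeting $B_0(z')$ stays in $B_1(z')$. So our cluster stays within two cells of the hull of $\gamma$. It has at most $(5k)^dL^{3/4}\le L^{4/5}$ sites.

\emph{Step 3: small $ij$-clusters average out.} Let $\xi_x^{ij}=\si_x^i-\si_x^j$ if $x$ lies in an $ij$-cluster of at most $L^{4/5}$ sites, and let $\xi_x^{ij}=0$ otherwise. By (\ref{swap}) and Hoeffding's inequality, for any coefficients $|f_x|\le1$,
\begin{equation}\label{xi}
\bP_3^\eta\Big(\Big|\sum_{x\in\la}f_x\xi_x^{ij}\Big|>\delta L^d\Big)\le2\exp(-c\delta^2L^{d-4/5}).
\end{equation}

\emph{Step 4: conclusion.} Suppose that C2 fails for some $r$, $u$ and $\kappa$. Take neighborhoods $\N^1,\N^2,\N^3$ of the profiles $u$, $m$ and $-m$, all determined by $Q_r$. Apply Lemma \ref{rough} with $E=\emptyset$ and with $E=Q_r$, and use (\ref{bc}). For infinitely many $L$ we find an $\eta$ in the event of Proposition \ref{peierls} such that
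\[
\bP_3^\eta\big(u_L^i\in\N^i\text{ for }i=1,2,3\big)\ge e^{-\kappa'L^{d-1}},
\]
where $\kappa'$ does not depend on the neighborhoods. For a fixed large $\kappa''>\kappa'$, this is much larger than the bounds (\ref{N}) and (\ref{xi}).

Now shrink the neighborhoods and use a countable dense family of test functions in (\ref{xi}). We obtain a sequence $L\to\infty$, and for each such $L$ a triple of configurations, with the following properties. The profiles converge weakly on $Q_r$ to $u^1=u$, $u^2=m$ and $u^3=-m$. The rescaled functions $\xi^{ij}$ converge weakly to $0$ on $Q_r$. Finally, $N\le\kappa''L^{d-1}$.

By the last property, the rescaled functions $\bar\chi^i$ are bounded in $BV(Q_r)$. Along a subsequence they converge in $L^1(Q_r)$ to $\chi_{E_i}$, where $E_i\subset Q_r$ has finite perimeter. By Step 2, $\si^i-\si^j=\xi^{ij}$ on $\{\bar\chi^i=\bar\chi^j\}\cap\la$, except at $O(L^{d-1})$ sites. The indicator of this set converges strongly, so
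\[
u^i=u^j\quad\text{almost everywhere on }\{\chi_{E_i}=\chi_{E_j}\}\cap Q_r .
\]
Since $m\ne-m$, we have $\chi_{E_2}=-\chi_{E_3}$ almost everywhere on $Q_r$. Therefore $u=m\chi_{E_1}\chi_{E_2}=u_{E_1\triangle E_2}$ on $Q_r$. This contradicts the assumption on $u$, and Theorem \ref{thmC} is proved.
\end{proof}

\end{document}
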